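\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\refine}{refine}

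\title{Instance optimality of D\"orfler marking for every bulk parameter\\
in $H^1$ and $H(\curl)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the standard adaptive finite element method, with the residual estimator, D\"orfler marking, bisection, and no coarsening. We prove that: 1)~it is instance optimal, i.e., it reaches the total error of any competing bisection mesh with at most a constant times as many elements; 2)~this holds for every bulk parameter $\theta\in(0,1)$, so that the smallness condition on $\theta$ in the theory of optimal rates is unnecessary; 3)~this holds for every polynomial degree, for Lagrange elements in every space dimension and for N\'ed\'elec elements in three dimensions; 4)~the problem may be nonsymmetric or indefinite, provided that its discretizations are uniformly inf--sup stable. The proof starts from the equivalence of global-best and local-best approximations. As a result of independent interest, we show that the estimator is concentrated, up to an exponentially small remainder, near those elements where the local-best error of the exact solution is concentrated.
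\end{abstract}

\section{Introduction}

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz polyhedral domain carrying a second-order problem posed in $H^1_0(\Omega)$ or, for $n=3$, in $H_0(\curl,\Omega)$; Section~\ref{sec_set} gives the details. The standard adaptive finite element method generates meshes $\T_0,\T_1,\dots$ by the loop
\begin{equation}\label{loop}
\textsf{solve}\longrightarrow\textsf{estimate}\longrightarrow\textsf{mark}\longrightarrow\textsf{refine}.
\end{equation}
Following D\"orfler~\cite{Dor}, one marks as few elements as possible that together carry a fraction $\theta$ of the squared estimator. Ideally, the method should:
\begin{enumerate}
\item\label{p1} \emph{converge linearly};
\item\label{p2} be \emph{rate optimal}, i.e., attain every algebraic rate that some sequence of bisection meshes attains;
\item\label{p3} be \emph{instance optimal}, i.e., be comparable to the best mesh for the given data at every level of accuracy, whether or not the best errors decay algebraically;
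\item\label{p4} have these properties for \emph{every} $\theta\in(0,1)$;
\item\label{p5} have them in \emph{any dimension}, for \emph{any polynomial degree}, and in $H(\curl)$ as well as in $H^1$;
\item\label{p6} need \emph{no coarsening} and no other change to~\eqref{loop}.
\end{enumerate}

Much is known about~\eqref{loop}. Property~\ref{p1} holds for all $\theta$, see Casc\'on \emph{et al.}~\cite{CKNS} and the references therein. Binev, Dahmen, and DeVore~\cite{BDD} obtained property~\ref{p2} by adding a coarsening step, thus giving up property~\ref{p6}. Stevenson~\cite{Ste07} removed the coarsening under the condition $\theta<\theta_\star$, where $\theta_\star$ depends on the constants of the a posteriori analysis. This condition reappears in~\cite{CKNS}, in the $H(\curl)$ theory of Zhong \emph{et al.}~\cite{ZCSWX}, in the axioms of Carstensen \emph{et al.}~\cite{CFPP}, and in the inf--sup stable setting of Feischl~\cite{Fei}. The recent work of Chaumont-Frelet \emph{et al.}~\cite{CDGV} makes the threshold independent of the polynomial degree, but keeps it. The guaranteed values of $\theta_\star$ computed by Carstensen and Hellwig~\cite{CH} are orders of magnitude below those used in practice. Diening and Kreuzer~\cite{DK} state as an open question whether the threshold is necessary for finite element methods. They show, by an example that does not come from a differential equation, that the axioms alone cannot remove it.

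Property~\ref{p3} was obtained without coarsening by Diening, Kreuzer, and Stevenson~\cite{DKS}, for a \emph{modified maximum} marking strategy and the Poisson problem in \emph{two} dimensions. The extensions by Kreuzer and Schedensack~\cite{KS} and by Innerberger and Praetorius~\cite{IP} keep this type of marking and remain planar. We know of no instance optimality result for D\"orfler marking without coarsening, however small $\theta$ is.

Our goal is to establish all of the properties~\ref{p1}--\ref{p6} at once. The main result is Theorem~\ref{thm_opt}. Its Corollary~\ref{cor_rate} answers the question of~\cite{DK}: no threshold is needed.

We borrow the central idea from Chaumont-Frelet and Vohral\'ik~\cite{CV}, where adaptive algorithms are not studied. They localize a function by a partition of unity and obtain a conforming approximation whose error is bounded, locally, by the \emph{local-best} errors on single elements. This builds on Veeser~\cite{Vee} in $H^1$ and on Ern \emph{et al.}~\cite{EGSV} in $H(\dv)$. We use it in two ways. First, the total error becomes a sum of contributions that depend on the simplex but not on the surrounding mesh. This lets us compare the current mesh with a competitor and with a \emph{later mesh of the algorithm} simultaneously, which leads to property~\ref{p3}. The lower diamond estimate of~\cite{DKS} plays a related role there. Second, the approximation error splits into functions with small supports. We prove that the Galerkin projection couples two such functions only weakly, unless they have similar sizes and positions. The result is Theorem~\ref{thm_loc}, which replaces discrete reliability and leads to property~\ref{p4}. This decay is akin to the compressibility of operators in wavelet coordinates~\cite{CDD} and to local energy estimates~\cite{DGS}. Our proof needs neither a multilevel basis nor elliptic regularity.

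Section~\ref{sec_set} introduces the setting, and Section~\ref{sec_main} states the main results. Section~\ref{sec_local} studies functions with small supports. The two theorems are proved in Sections~\ref{sec_pf_loc} and~\ref{sec_pf_opt}. Appendix~\ref{app} contains a lemma on perturbed contractions.

\section{Setting and notation}\label{sec_set}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2(\Omega)$ scalar product and norm, with a subscript for subsets. The notation $x\ls y$ means $x\le Cy$, and $x\approx y$ means $x\ls y\ls x$. The constant $C$ depends only on the initial mesh, the polynomial degree, the coefficients, and the inf--sup constant $\alpha$ below. It never depends on the right-hand side, on the current mesh, or on $\theta$. The letter $c$ denotes positive integers with the same dependencies, and may change from one occurrence to the next.

\subsection{Bisection meshes and patches}

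Let $\T_0$ be a conforming simplicial mesh of $\Omega$ satisfying the matching condition of~\cite[Section~4]{Ste08}. We use the bisection rule described there, which is newest vertex bisection for $n=2$. Repeated bisection generates a forest of closed simplices. The \emph{generation} $g(T)$ is the number of bisections leading from $\T_0$ to $T$, and $h_T:=|T|^{1/n}$.

A \emph{partition} is obtained from $\T_0$ by finitely many bisections, and a \emph{mesh} is a conforming partition. The elements of a partition $\PP$ have exactly $\#\PP-\#\T_0$ strict ancestors. We write $\C\le\T$ if each $T\in\T$ lies in some $K\in\C$, and then call $g(T)-g(K)$ the \emph{depth of $T$ below $\C$}. For an element $T$ of a mesh $\T$, let $\T^0(T):=\{T\}$, and let $\T^{j+1}(T)$ consist of the elements of $\T$ that touch an element of $\T^j(T)$. The union of the elements of $\T^j(T)$ is denoted by $\omega^j_\T(T)$.

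For $\M\subset\T$, let $\refine(\T,\M)$ be the coarsest mesh $\T'\ge\T$ in which all elements of $\M$ are bisected. We use the following facts.
\begin{itemize}
\item[(B1)] All simplices are uniformly shape regular, and $\diam T\approx h_T\approx2^{-g(T)/n}$. In a mesh, each element touches at most $c$ others, and their generations differ from its own by at most $c$.
\item[(B2)] For each $K\in\refine(\T,\M)\setminus\T$, there is $T\in\M$ with $g(K)\le g(T)+1$ and $\dist(K,T)\ls2^{-g(K)/n}$, see~\cite[Section~5]{Ste08}. The depth of $K$ below $\T$ is at most a constant $c_1$, see~\cite{GSS}.
\item[(B3)] If $\T_{k+1}=\refine(\T_k,\M_k)$ for all $k$, then $\#\T_\ell-\#\T_0\ls\sum_{k<\ell}\#\M_k$, see~\cite{BDD} and~\cite[Section~6]{Ste08}.
\end{itemize}

\subsection{Model problems and their discretization}

Fix $p\ge1$, and let $P_p(T)$ denote the polynomials of degree at most $p$, scalar- or vector-valued. The real coefficients $A$, $b$, $\varrho$ are constant on each element of $\T_0$. We treat two cases together.
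\begin{itemize}
\item[(D)] \emph{Diffusion.} Here $V:=H^1_0(\Omega)$, $Dv:=(v,\nabla v)$, $f\in L^2(\Omega)$, and
\[
a(v,w):=(A\nabla v,\nabla w)+(b\cdot\nabla v+\varrho v,w).
\]
The local space is $X(T):=P_p(T)$.
\item[(M)] \emph{Maxwell.} Here $n=3$, $V:=H_0(\curl,\Omega)$, $Dv:=(v,\curl v)$, $f\in H(\dv,\Omega)$, and
\[
a(v,w):=(A\curl v,\curl w)+(\varrho v,w).
\]
The local space is the N\'ed\'elec space $X(T):=P_{p-1}(T)+x\times P_{p-1}(T)$.
\end{itemize}
In both cases, $a(v,w)=(\m{\mathbb A}Dv,Dw)$ for a matrix $\mathbb A$ that is constant on each element of $\T_0$. We set $\|v\|_V:=\|Dv\|$ and $V(\T):=\{v\in V;\ v|_T\in X(T)\ \forall T\in\T\}$.

We assume that, for $W=V$ and for $W=V(\T)$ with any mesh $\T$, the form $a$ induces an isomorphism $W\to W'$ whose inverse has norm at most $1/\alpha$. This is automatic if $a$ is coercive. The adjoint form $a^*(v,w):=a(w,v)$ then has the same property. The exact solution $u\in V$ satisfies $a(u,v)=(f,v)$ for all $v\in V$. The Galerkin projection $P_\T:V\to V(\T)$ is given by $a(v-P_\T v,\varphi)=0$ for all $\varphi\in V(\T)$, and $u_\T:=P_\T u$.

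\subsection{Local-best errors}

Let $\Pi_T$ be the $L^2(T)$-orthogonal projector onto $P_p(T)$. For any simplex $T$ of the forest, define
\begin{equation}\label{def_eps}
\beta(T;v):=\min_{w\in X(T)}\|D(v-w)\|_T,\qquad \eps(T)^2:=\beta(T;u)^2+\osc(T)^2.
\end{equation}
Here $\osc(T)^2:=h_T^2\|f-\Pi_Tf\|_T^2$ in case (D), and the term $h_T^2\|\dv f-\Pi_T\dv f\|_T^2$ is added in case (M). For a set $\mathcal S$ of simplices, we put $\eps(\mathcal S)^2:=\sum_{T\in\mathcal S}\eps(T)^2$, and likewise for the other elementwise quantities. No mesh enters~\eqref{def_eps}. Since local polynomials restrict to subsimplices,
\begin{equation}\label{subadd}
\eps(\mathcal S)\le\eps(T)\qquad\text{for any set $\mathcal S$ of non-overlapping simplices of the forest contained in $T$.}
\end{equation}
The \emph{total error} on a mesh $\T$ is $E(\T):=(\|u-u_\T\|_V^2+\osc(\T)^2)^{1/2}$.

\subsection{Residual estimators}

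With $[\![\cdot]\!]$ the jump and $\nu_T$ the unit normal, the estimator is given in case (D) by
\[
\eta_\T(T)^2:=h_T^2\|f+\dv(A\nabla u_\T)-b\cdot\nabla u_\T-\varrho u_\T\|_T^2+h_T\|[\![A\nabla u_\T]\!]\cdot\nu_T\|^2_{\partial T\cap\Omega},
\]
and in case (M) by
\begin{align*}
\eta_\T(T)^2:={}&h_T^2\|f-\curl(A\curl u_\T)-\varrho u_\T\|_T^2+h_T^2\|\dv(f-\varrho u_\T)\|_T^2\\
&+h_T\|[\![A\curl u_\T]\!]\times\nu_T\|^2_{\partial T\cap\Omega}+h_T\|[\![\varrho u_\T]\!]\cdot\nu_T\|^2_{\partial T\cap\Omega}.
\end{align*}
We abbreviate $\eta_\T:=\eta_\T(\T)$. Three standard properties will be needed: reliability, local efficiency, and estimator reduction. For meshes $\T\le\T'$ and $T\in\T$, they read
\begin{align}
E(\T)&\ls\eta_\T,\label{rel}\\
\eta_\T(T)&\ls\sup_{0\ne v\in V,\ \supp v\subset\omega^1_\T(T)}\frac{a(u-u_\T,v)}{\|v\|_V}+\osc(\T^1(T)),\label{eff}\\
\eta_{\T'}&\le\big(\eta_\T^2-(1-2^{-1/n})\,\eta_\T(\T\setminus\T')^2\big)^{1/2}+C\|u_{\T'}-u_\T\|_V.\label{red}
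\end{align}
For~\eqref{rel} and the bubble-function bound~\eqref{eff}, see~\cite{Ver} in case (D) and~\cite{BHHW,Sch} in case (M). For~\eqref{red}, see~\cite{CKNS,ZCSWX}.

\subsection{Quasi-orthogonality}

Let $W=V$ or $W=V(\T)$, let $z\in W$, and let $\C_0\le\C_1\le\dots$ be meshes with $V(\C_j)\subset W$. By Feischl's theorem~\cite{Fei}, there is $\nu\in(0,1]$, depending only on $\alpha$ and on the norm of $a$, such that the Galerkin approximations $z_j:=P_{\C_j}z$ satisfy
\begin{equation}\label{qo}
\sum_{j=i}^{i+N-1}\|z_{j+1}-z_j\|_V^2\ls N^{1-\nu}\|z-z_i\|_V^2\qquad\forall i\ge0,\ N\ge1.
\end{equation}
If $a$ is symmetric and coercive, this is the Pythagoras identity, and $\nu=1$.

\section{Main results}\label{sec_main}

\subsection{Localization of the estimator by local-best errors}

We measure the proximity of two simplices in terms of both their positions and their sizes.

\begin{definition}[$L$-close simplices]\label{def_close}
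Let $L\ge0$ be an integer. Two simplices $T$ and $T'$ are \emph{$L$-close} if
\[
|g(T)-g(T')|\le L\qquad\text{and}\qquad\dist(T,T')\le2^{(L-\min\{g(T),g(T')\})/n}.
\]
For a subset $\R$ of a mesh $\T$, the set $\N_L(\R)$ consists of the elements of $\T$ that are $L$-close to some element of $\R$.
\end{definition}

\begin{theorem}[Localization of the estimator]\label{thm_loc}
There is $\gamma>0$, with the same dependencies as the hidden constants, such that for every mesh $\T$, every subset $\R\subset\T$, and every $L\ge0$,
\begin{align}
\#\N_L(\R)&\ls4^L\,\#\R,\label{count}\\
\eta_\T\big(\T\setminus\N_L(\R)\big)&\ls2^{-\gamma L}\eps(\T)+\eps(\T\setminus\R).\label{loc}
\end{align}
\end{theorem}

\begin{remark}[Theorem~\ref{thm_loc} and discrete reliability]
Suppose that refining $\R$ would reduce the error by a large factor. Discrete reliability then shows that the neighbors of $\R$ carry \emph{some} fixed fraction of $\eta_\T^2$, and this fraction is the threshold $\theta_\star$. By~\eqref{loc}, a boundedly larger set carries \emph{any} prescribed fraction less than one. The proof uses the spatial structure of the problem, which the axioms of~\cite{CFPP} do not encode. There is thus no conflict with the example in~\cite{DK}.
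\end{remark}

\subsection{Instance optimality for every bulk parameter}

\begin{definition}[Adaptive algorithm]\label{def_alg}
Let $\theta\in(0,1)$ and $C_{\min}\ge1$. For $\ell=0,1,\dots$:
\begin{enumerate}
\item Compute $u_{\T_\ell}$ and the indicators $\eta_{\T_\ell}(T)$, $T\in\T_\ell$.
\item Choose a set $\M_\ell\subset\T_\ell$ with
\begin{equation}\label{doerfler}
\theta\,\eta_{\T_\ell}^2\le\eta_{\T_\ell}(\M_\ell)^2,
\end{equation}
whose cardinality is at most $C_{\min}$ times the smallest possible one.
\item Set $\T_{\ell+1}:=\refine(\T_\ell,\M_\ell)$.
\end{enumerate}
\end{definition}

\begin{theorem}[Instance optimality]\label{thm_opt}
Let $\theta\in(0,1)$ be arbitrary. There are a constant $C_1$ and an integer $C_2\ge1$ such that, for every $\ell\ge0$ and every partition $\PP$,
\begin{equation}\label{opt}
C_2(\#\PP-\#\T_0)\le\#\T_\ell-\#\T_0\quad\Longrightarrow\quad E(\T_\ell)\le C_1\,\eps(\PP).
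\end{equation}
There holds $C_1\ls(1-\theta)^{-1/2}$ and $C_2\ls C_{\min}[\theta(1-\theta)]^{-\mu}$, where $\mu>0$ has the same dependencies as the hidden constants. Moreover, there is $C_3$, with these dependencies and depending also on $\theta$ and $C_{\min}$, such that for every mesh $\T_*$,
\begin{equation}\label{opt_one}
C_3\,\#\T_*\le\#\T_\ell\quad\Longrightarrow\quad E(\T_\ell)\le E(\T_*).
\end{equation}
\end{theorem}

\begin{remark}[The competitors in Theorem~\ref{thm_opt}]
If $\PP$ is a mesh, then $\eps(\PP)\le E(\PP)$, so that~\eqref{opt} contains instance optimality in the sense of~\cite{DKS}. However, $\PP$ may have arbitrary hanging nodes, and $\eps(\PP)$ is an error of approximation by discontinuous piecewise polynomials chosen with full knowledge of $u$. If $f$ is a polynomial of degree at most $p$ on each element of $\T_0$, the oscillation vanishes and the theorem concerns the error $\|u-u_{\T_\ell}\|_V$ alone.
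\end{remark}

\subsection{Optimal rates without a threshold}

\begin{corollary}[Rate optimality]\label{cor_rate}
Let $\theta\in(0,1)$ and $s>0$. Suppose that for every integer $N\ge0$ there is a partition $\PP_N$ with $\#\PP_N-\#\T_0\le N$ and $\eps(\PP_N)\le\Lambda(N+1)^{-s}$. Then
\[
E(\T_\ell)\le C_1C_2^s\,\Lambda\,(\#\T_\ell-\#\T_0+1)^{-s}\qquad\forall\ell\ge0.
\]
\end{corollary}

\begin{remark}[Scope]
The value $\theta=1$ must be excluded: it generally amounts to uniform refinement, which is suboptimal at re-entrant corners. Our constants depend on $p$, so the results do not contain the degree-robust estimates of~\cite{CDGV}. The discrete problems are assumed to be solved exactly.
\end{remark}

\section{Functions with small supports}\label{sec_local}

\subsection{A local-best decomposition}

The following lemma is the form in which we use the idea of~\cite{CV,Vee}.

\begin{lemma}[Local-best decomposition]\label{lem_dec}
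There is an integer $\kappa$ with $1\le\kappa\ls1$ such that, for every mesh $\T$, every $v\in V$ can be written as
\begin{equation}\label{dec}
v=v^\flat+\sum_{T\in\T}v_T,\qquad v^\flat\in V(\T),\quad v_T\in V_T,\quad\|v_T\|_V\ls\beta(\T^\kappa(T);v),
\end{equation}
where $V_T:=\{w\in V;\ \supp w\subset\omega_\T^\kappa(T)\}$.
\end{lemma}

\begin{proof}
Let $\psi^{\mathsf a}$ be the hat function of a vertex $\mathsf a$ of $\T$. We construct one summand per vertex. To obtain~\eqref{dec}, one then assigns each vertex to an element containing it.

\emph{Case (D).} On each $T\in\T$, let $q|_T\in P_p(T)$ minimize $\|\nabla(v-q)\|_T$ and have the same mean value as $v$. The Poincar\'e and trace inequalities give
\[
h_T^{-1}\|v-q\|_T+\|\nabla(v-q)\|_T+h_T^{-1/2}\|v-q\|_{\partial T}\ls\beta(T;v).
\]
Let $v^\flat\in V(\T)$ be obtained by averaging the nodal values of $q$ and setting the boundary values to zero. By~\cite{KP},
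\[
h_T^{-1}\|q-v^\flat\|_T+\|\nabla(q-v^\flat)\|_T\ls\sum_Fh_T^{-1/2}\|[\![q]\!]\|_F,
\]
where $F$ runs over the faces touching $T$, and the jump is the trace on boundary faces. Since $[\![q]\!]=[\![q-v]\!]$, the function $w:=v-v^\flat$ satisfies $h_T^{-1}\|w\|_T+\|\nabla w\|_T\ls\beta(\T^1(T);v)$. The summands are $\psi^{\mathsf a}w$.

\emph{Case (M).} Let $Q:V\to V(\T)$ be the commuting projector of~\cite{CV}. That paper assumes contractible vertex patches, which holds in a triangulated Lipschitz domain. Set $w:=v-Qv$, and let $o(K)$ be the $L^2(K)$-distance from $\curl v$ to the Raviart--Thomas space of degree $p-1$. Theorem~3.6 of~\cite{CV} and Step~1 of the proof of its Lemma~5.2 state that
\[
\|w\|_T^2\ls\sum_{K\in\T^2(T)}\Big\{\min_{\xi\in X(K)}\|v-\xi\|_K^2+h_K^2o(K)^2\Big\},\qquad
\|\curl w\|_T^2\ls\sum_{K\in\T^2(T)}o(K)^2.
\]
The Raviart--Thomas space contains $\curl X(K)$, so $\|Dw\|_T\ls\beta(\T^2(T);v)$. Next, by Sch\"oberl~\cite[Theorem~1]{Sch}, we can write $w=w^\flat+\nabla\phi+\zeta$ with $w^\flat\in V(\T)$, $\phi\in H^1_0(\Omega)$, $\zeta\in[H^1_0(\Omega)]^3$, and
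\[
h_T^{-1}\|\phi\|_T+\|\nabla\phi\|_T+h_T^{-1}\|\zeta\|_T+\|\nabla\zeta\|_T\ls\|Dw\|_{\omega^c_\T(T)}.
\]
We take $v^\flat:=Qv+w^\flat$ and the summands $\nabla(\psi^{\mathsf a}\phi)+\psi^{\mathsf a}\zeta$.
\end{proof}

From now on, $\kappa$ is fixed. For $\mathcal S\subset\T$ and a family $v_T\in V_T$, we write
\[
v_{\mathcal S}:=\sum_{T\in\mathcal S}v_T,\qquad|v|_{\mathcal S}^2:=\sum_{T\in\mathcal S}\|v_T\|_V^2.
\]
The patches have bounded overlap by (B1), so that
\begin{equation}\label{overlap}
\|v_{\mathcal S}\|_V\ls|v|_{\mathcal S}.
\end{equation}
Let $r_T\in V_T$ be the local Riesz representative of the residual, defined by $(Dr_T,Dv)=a(u-u_\T,v)$ for all $v\in V_T$. Its definition and~\eqref{eff} give
\begin{equation}\label{riesz}
|r|_{\mathcal S}^2=a(u-u_\T,r_{\mathcal S}),\qquad\eta_\T(T)\ls\|r_T\|_V+\osc(\T^1(T)).
\end{equation}

\begin{lemma}[Equivalence of the error measures]\label{lem_equiv}
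For every mesh $\T$, there holds $E(\T)\approx\eps(\T)\approx\eta_\T$.
\end{lemma}

\begin{proof}
By C\'ea's lemma, \eqref{dec}, and~\eqref{overlap}, we have $\beta(\T;u)\le\|u-u_\T\|_V\ls\|u-u^\flat\|_V\ls\beta(\T;u)$. Thus $E(\T)\approx\eps(\T)$. From~\eqref{riesz} and~\eqref{overlap}, we get $|r|_\T\ls\|u-u_\T\|_V$, so that $\eta_\T\ls E(\T)$. The converse is~\eqref{rel}.
\end{proof}

\subsection{Cancellation against coarse polynomials}

Let $v\in V$, extended by zero, and let $x_0\in\mathbb R^n$. Integration by parts gives $\int\nabla v=0$ and $n\int v=-\int(x-x_0)\cdot\nabla v$ in case (D). In case (M), it gives $\int\curl v=0$ and $2\int v=\int(x-x_0)\times\curl v$. In both cases, therefore,
\begin{equation}\label{moment}
\Big|\int_\Omega Dv\Big|\ls h_T\|Dv\|_{L^1(\Omega)}\qquad\forall v\in V_T.
\end{equation}
This yields a strengthened Cauchy--Schwarz inequality of the kind familiar from multilevel methods, cf.~\cite{BY}.

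\begin{lemma}[Cancellation]\label{lem_canc}
Let $\C\le\T$ be meshes, and let $G$ be a field whose components are polynomials of degree at most $p$ on each element of $\C$. Let all elements of $\B\subset\T$ have depth at least $m$ below $\C$. Then, for any $v_T\in V_T$, $T\in\B$,
\[
|(G,Dv_\B)|\ls\sigma^m\|G\|\,|v|_\B,\qquad\sigma:=2^{-1/(2n)}.
\]
\end{lemma}

\begin{proof}
For $m\le0$, this follows from~\eqref{overlap}, so let $m>0$. For $K\in\C$, let $G_K$ be the supremum of $|G|$ on $\omega_\C^\kappa(K)$. Inverse inequalities give $\sum_KG_K^2|K|\ls\|G\|^2$ and $|\nabla G|\ls G_K/h_K$ in $K$. Let $T\in\B$ lie in $K$. Then $h_T\ls2^{-m/n}h_K$, $\omega^\kappa_\T(T)\subset\omega_\C^\kappa(K)$, and $\|Dv_T\|_{L^1(\Omega)}\ls|T|^{1/2}\|v_T\|_V$.

Suppose first that $\omega_\T^\kappa(T)\subset K$. Subtracting from $G$ its value at a point of $T$ and using~\eqref{moment} together with $h_K\ls1$, we find
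\[
|(G,Dv_T)|\ls\Big(\frac{h_T}{h_K}+h_T\Big)G_K|T|^{1/2}\|v_T\|_V\ls2^{-m/n}G_K|T|^{1/2}\|v_T\|_V.
\]
Otherwise, $T$ lies within distance $C2^{-m/n}h_K$ of $\partial K$. The elements of this second kind have total volume $\ls2^{-m/n}|K|$, and each satisfies $|(G,Dv_T)|\ls G_K|T|^{1/2}\|v_T\|_V$. The Cauchy--Schwarz inequality, first over $T\subset K$ and then over $K$, concludes the proof.
\end{proof}

\subsection{Approximation of a discrete solution on coarser meshes}

\begin{lemma}[Geometric convergence]\label{lem_geo}
Let $\C_0\le\T$ be meshes, and define $\C_{i+1}:=\refine(\C_i,\C_i\setminus\T)$. Let $G$ be polynomial of degree at most $p$ on each element of $\C_0$, and let $z\in V(\T)$ satisfy
\[
a(z,\varphi)=(G,D\varphi)\qquad\forall\varphi\in V(\T).
\]
Then $\C_i\le\T$ for all $i$, and $z_i:=P_{\C_i}z$ satisfies $\|z-z_i\|_V\ls2^{-\gamma_0i}\|G\|$. Here $\gamma_0>0$ has the same dependencies as the hidden constants.
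\end{lemma}

\begin{proof}
The marked elements are bisected in $\T$, so $\C_i\le\T$ follows from the minimality of $\refine$. Define
\[
d_j:=\|z_j-z_{j-1}\|_V,\qquad x_i:=\sigma^i\|G\|+\sum_{j=1}^i\sigma^{i-j}d_j,\qquad\text{so that}\quad x_{i+1}=\sigma x_i+d_{i+1}.
\]

\emph{Step 1.} We show that $\|z-z_i\|_V\ls x_i$. Let $\varphi\in V(\T)$, and decompose it by Lemma~\ref{lem_dec} \emph{on the mesh $\C_i$}, as $\varphi=\varphi^\flat+\varphi_\B$ with $\B:=\{K\in\C_i;\ \varphi_K\ne0\}$. Then $|\varphi|_\B\ls\|\varphi\|_V$ and $\varphi_\B\in V(\T)$.

Since $\beta(\cdot\,;\varphi)$ vanishes on $\C_i\cap\T$, each $K\in\B$ has some $K'\in\C_i\setminus\T$ within $\kappa$ layers. The ancestors of $K'$ were marked at all previous steps, so $K'$ has depth at least $i-j$ below $\C_j$ for $0\le j\le i$. The ancestors of $K$ and $K'$ in $\C_j$ are also within $\kappa$ layers of each other. By (B1), $K$ thus has depth at least $i-j-c$ below $\C_j$. Galerkin orthogonality gives
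\[
a(z-z_i,\varphi)=a(z-z_i,\varphi_\B)=(G-\mathbb ADz_0,D\varphi_\B)-\sum_{j=1}^i(\mathbb AD(z_j-z_{j-1}),D\varphi_\B).
\]
We apply Lemma~\ref{lem_canc} to the first term with the coarse mesh $\C_0$, and to the $j$th summand with $\C_j$. As $\|z_0\|_V\ls\|G\|$, we obtain $|a(z-z_i,\varphi)|\ls x_i\|\varphi\|_V$. The inf--sup condition on $V(\T)$ gives the claim.

\emph{Step 2.} For $j>i$, C\'ea's lemma and Step~1 give $d_j\ls\|z-z_i\|_V\ls x_i$. The recursion then yields $x_j\ls x_i$ for all $j\ge i$. Together with Lemma~\ref{lem_seq}, this gives $x_{i+N}^2\ls N^{-\nu}x_i^2$. Hence $x_{i+N}\le x_i/2$ for a fixed $N\ls1$ and all $i$. Since $x_0=\|G\|$, the assertion follows with $\gamma_0:=1/N$.
\end{proof}

\section{Proof of Theorem~\ref{thm_loc}}\label{sec_pf_loc}

We start with the decay property of the Galerkin projection.

\begin{proposition}[Weak coupling of separated families]\label{prop_orth}
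Let $\T$ be a mesh, and let $\A,\B\subset\T$ be such that no element of $\A$ is $L$-close to an element of $\B$. Then, for any $w_T\in V_T$, $T\in\A$, and $v_T\in V_T$, $T\in\B$,
\[
|a(P_\T w_\A,v_\B)|\ls2^{-\gamma L}|w|_\A|v|_\B,
\]
where $\gamma>0$ has the same dependencies as the hidden constants.
\end{proposition}

\begin{proof}
\emph{Step 1 (reduction to single generations).} Let $\A_g$ and $\B_g$ collect the elements of generation $g$. It suffices to find $\gamma>0$ such that
\begin{equation}\label{gen}
|a(P_\T w_{\A_g},v_{\B_{g'}})|\ls2^{-2\gamma\max\{|g-g'|,L\}}|w|_{\A_g}|v|_{\B_{g'}}\qquad\forall g,g'.
\end{equation}
Indeed, the row and column sums of these factors are $\ls(L+1)2^{-2\gamma L}\ls2^{-\gamma L}$, and the Schur test applies.

Let $P_\T^*$ be the Galerkin projection of $a^*$. Then $a(P_\T w,v)=a(P_\T w,P_\T^*v)=a^*(P_\T^*v,w)$. Lemma~\ref{lem_geo} holds equally for $a^*$, with $\mathbb A$ transposed. We may therefore assume that $g\le g'$ and $\A_g\ne\emptyset$.

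\emph{Step 2 (a coarse mesh that resolves the data).} Let $\A^+:=\bigcup_{T\in\A_g}\T^\kappa(T)$. Let $G$ be the elementwise $L^2$-orthogonal projection of $\mathbb ADw_{\A_g}$ onto polynomials of degree $p$ on $\T$. It vanishes outside the elements of $\A^+$, and $\|G\|\ls|w|_{\A_g}$. Moreover, $z:=P_\T w_{\A_g}$ satisfies $a(z,\varphi)=(G,D\varphi)$ for all $\varphi\in V(\T)$.

Starting from $\T_0$, repeatedly mark all strict ancestors of elements of $\A^+$ and apply $\refine$, until none is left. All these meshes are $\le\T$, so the final mesh $\C_0$ contains $\A^+$. Hence $G$ is piecewise polynomial on $\C_0$. We claim that every $K\in\C_0$ satisfies
\begin{equation}\label{coarse}
g(K)\le g+c,\qquad\dist(K,T)\ls2^{-g(K)/n}\quad\text{for some }T\in\A_g.
\end{equation}
This is clear if $K\in\T_0$. Otherwise, (B2) provides a strict ancestor $\widehat T$ of some $T^+\in\A^+$ with
\[
g(K)\le g(\widehat T)+1\le g(T^+)\le g+c,\qquad\dist(K,\widehat T)\ls2^{-g(K)/n}.
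\]
Choose $T\in\A_g$ with $T^+\in\T^\kappa(T)$. The diameters of $\widehat T$ and of $\omega_\T^\kappa(T)$ are $\ls2^{-g(K)/n}$, and~\eqref{coarse} follows.

\emph{Step 3 (the elements of $\B_{g'}$ lie deep below $\C_0$).} Let $T'\in\B_{g'}$ lie in $K\in\C_0$, at depth $m=g'-g(K)$. By~\eqref{coarse}, we have $0\le g'-g\le m+c$, and some $T\in\A_g$ satisfies
\[
\dist(T,T')\ls2^{-g(K)/n}=2^{(m-g')/n}\le2^{(m-g)/n}.
\]
Thus $T$ and $T'$ are $(m+c)$-close. They are not $L$-close, so $m+c>L$. Consequently,
\[
m\ge m_0:=\max\{g'-g,L\}-c.
\]

\emph{Step 4 (conclusion).} If $m_0\le0$, then~\eqref{gen} follows from the stability of $P_\T$ and~\eqref{overlap}. Otherwise, take $\C_i$ and $z_i$ from Lemma~\ref{lem_geo}, with $i:=\lfloor m_0/(2c_1)\rfloor$. By (B2), the elements of $\B_{g'}$ have depth at least $m_0-c_1i\ge m_0/2$ below $\C_i$. Lemmas~\ref{lem_geo} and~\ref{lem_canc}, together with $\|z_i\|_V\ls\|G\|$, give
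\[
|a(z,v_{\B_{g'}})|\le|a(z-z_i,v_{\B_{g'}})|+|(\mathbb ADz_i,Dv_{\B_{g'}})|\ls\big(2^{-\gamma_0i}+\sigma^{m_0/2}\big)\|G\|\,|v|_{\B_{g'}}.
\]
This is~\eqref{gen} with $2\gamma:=\min\{\gamma_0/(2c_1),1/(4n)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_loc}]
\emph{Step 1 (cardinality).} Fix $T'\in\R$, of generation $g'$. The simplices of generation $g$ that are $L$-close to $T'$ lie in a ball of radius $\ls2^{(L-\min\{g,g'\})/n}$. They do not overlap and have volume $\approx2^{-g}$, so there are $\ls2^{L+\max\{g-g',0\}}$ of them. Summing over $|g-g'|\le L$ and over $T'$ gives~\eqref{count}.

\emph{Step 2 (separation).} By (B1), there is an integer $c_2\ls1$ with the following property: if $T$ is $L'$-close to $T'$ and $T''\in\T^{2\kappa}(T')$, then $T$ is $(L'+c_2)$-close to $T''$. In particular, all elements of $\T^{2\kappa}(T')$ are $c_2$-close to $T'$. For $L<2c_2$, the bound~\eqref{loc} follows from Lemma~\ref{lem_equiv}. Let thus $L\ge2c_2$, and set
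\[
\A:=\{T\in\T;\ \T^\kappa(T)\cap\R\ne\emptyset\},\qquad\B:=\T\setminus\N_L(\R).
\]
No element of $\A$ is $(L-c_2)$-close to an element of $\B$. Hence the patches $\omega_\T^\kappa(\cdot)$ of elements of $\A$ do not overlap those of elements of $\B$. Also, $\T^1(T)\cap\R=\emptyset$ for $T\in\B$.

\emph{Step 3 (the residual on $\B$).} Decompose $u=u^\flat+\sum_{T\in\T}w_T$ by Lemma~\ref{lem_dec}. Then
\[
|w|_\A\ls\eps(\T),\qquad|w|_{\T\setminus\A}\ls\eps(\T\setminus\R).
\]
Since $P_\T u^\flat=u^\flat$, we have $u-u_\T=(I-P_\T)(w_\A+w_{\T\setminus\A})$. By Step~2, $a(w_\A,r_\B)=0$. Thus~\eqref{riesz}, Proposition~\ref{prop_orth}, and the stability of $P_\T$ give
\[
|r|_\B^2=-a(P_\T w_\A,r_\B)+a\big((I-P_\T)w_{\T\setminus\A},r_\B\big)\ls\big(2^{-\gamma L}\eps(\T)+\eps(\T\setminus\R)\big)|r|_\B.
\]
Finally, \eqref{riesz} and Step~2 show that $\eta_\T(\B)\ls|r|_\B+\osc(\T\setminus\R)$. This proves~\eqref{loc}.
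\end{proof}

\section{Proof of Theorem~\ref{thm_opt} and of Corollary~\ref{cor_rate}}\label{sec_pf_opt}

We first recall the known convergence of the algorithm~\cite{CKNS,CFPP,Fei}, keeping track of $\theta$.

\begin{lemma}[Error reduction after $J$ steps]\label{lem_conv}
Let $\theta\in(0,1]$. Let $\T_{k+1}=\refine(\T_k,\M_k)$ be a sequence that starts from any mesh and satisfies~\eqref{doerfler}. Then
\[
\eps(\T_{k+J})\ls\theta^{-1}J^{-\nu/2}\eps(\T_k)\qquad\forall k\ge0,\ J\ge1.
\]
\end{lemma}

\begin{proof}
By~\eqref{red} and~\eqref{doerfler}, $\eta_{\T_{k+1}}\le q\,\eta_{\T_k}+C\|u_{\T_{k+1}}-u_{\T_k}\|_V$ with $q^2:=1-(1-2^{-1/n})\theta$, so that $1-q\gtrsim\theta$. In view of~\eqref{rel}, Lemma~\ref{lem_seq} applies to $x_k:=\eta_{\T_k}$. We conclude by Lemma~\ref{lem_equiv}, since $\eps(\T_k)$ is nonincreasing by~\eqref{subadd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_opt}]
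Let $\delta\in(0,1)$ and integers $J,L\ge1$ be parameters, to be fixed in Step~2. In Steps~1--3, let $\PP$ be a partition with
\begin{equation}\label{hyp}
\eps(\PP)\le\delta\,\eps(\T_\ell).
\end{equation}

\emph{Step 1 (elements refined both by the algorithm and by the competitor).} For $k<\ell$, define
\[
\R_k:=\{T\in\T_k;\ T\notin\T_{k+J}\text{ and $T$ is a strict ancestor of an element of }\PP\}.
\]
An element of $\T_k\setminus\R_k$ either belongs to $\T_{k+J}$ or is contained in an element of $\PP$. Hence~\eqref{subadd}, Lemma~\ref{lem_conv}, \eqref{hyp}, and $\eps(\T_\ell)\le\eps(\T_k)$ give
\begin{equation}\label{outside}
\eps(\T_k\setminus\R_k)\le\eps(\T_{k+J})+\eps(\PP)\ls\big(\theta^{-1}J^{-\nu/2}+\delta\big)\eps(\T_k).
\end{equation}

\emph{Step 2 (a set that satisfies the marking criterion).} By Theorem~\ref{thm_loc}, \eqref{outside}, and Lemma~\ref{lem_equiv}, there is a constant $C_0$ with $1\le C_0\ls1$ such that
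\[
\eta_{\T_k}\big(\T_k\setminus\N_L(\R_k)\big)\le C_0\big(2^{-\gamma L}+\theta^{-1}J^{-\nu/2}+\delta\big)\eta_{\T_k}.
\]
Set $\delta:=(1-\theta)^{1/2}/(3C_0)$. Let $L$ and $J$ be the smallest integers with $2^{-\gamma L}\le\delta$ and $\theta^{-1}J^{-\nu/2}\le\delta$. The right-hand side is then at most $(1-\theta)^{1/2}\eta_{\T_k}$, so that $\N_L(\R_k)$ satisfies~\eqref{doerfler}. The choice of $\M_k$ and~\eqref{count} yield
\begin{equation}\label{marks}
\#\M_k\le C_{\min}\,\#\N_L(\R_k)\ls C_{\min}4^L\,\#\R_k.
\end{equation}

\emph{Step 3 (counting).} Let $T$ belong to one of the sets $\R_k$. The indices $j$ with $T\in\T_j$ form a finite interval; let $j_T$ be the last one. Then $T\in\R_k$ requires $j_T-J<k\le j_T$. So each of the $\#\PP-\#\T_0$ strict ancestors of the elements of $\PP$ lies in at most $J$ of the sets $\R_k$. From (B3) and~\eqref{marks}, we infer
\begin{equation}\label{total}
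\#\T_\ell-\#\T_0\ls C_{\min}4^L\sum_{k<\ell}\#\R_k\le C_{\min}4^LJ\,(\#\PP-\#\T_0).
\end{equation}

\emph{Step 4 (proof of~\eqref{opt}).} Let $C'$ be the full constant in~\eqref{total}, and set $C_2:=\lceil2C'\rceil$. Since $4^L\ls(1-\theta)^{-1/\gamma}$ and $J\ls[\theta^2(1-\theta)]^{-1/\nu}$, the integer $C_2$ obeys the stated bound. Let $\PP$ satisfy the hypothesis of~\eqref{opt}. If $\T_\ell=\T_0$, then $\PP=\T_0$, and Lemma~\ref{lem_equiv} gives the conclusion. Otherwise, \eqref{total} cannot hold, so~\eqref{hyp} fails. Thus $E(\T_\ell)\ls\eps(\T_\ell)<\delta^{-1}\eps(\PP)$, which is~\eqref{opt}.

\emph{Step 5 (proof of~\eqref{opt_one}).} Let $\T_*^{(j)}$ be obtained from $\T_*$ by $j$ calls of $\refine$ with all elements marked. By (B2), $\#\T_*^{(j)}\le2^{c_1j}\#\T_*$. By Lemma~\ref{lem_conv} with the parameter $1$, there is $j$, depending only on $C_1$ and the hidden constants, such that
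\[
C_1\eps(\T_*^{(j)})\le\eps(\T_*)\le E(\T_*).
\]
Set $C_3:=2^{c_1j}C_2+1$. If $C_3\#\T_*\le\#\T_\ell$, then~\eqref{opt} applies to $\PP:=\T_*^{(j)}$, and~\eqref{opt_one} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_rate}]
Apply~\eqref{opt} to $\PP_N$ with $N:=\lfloor(\#\T_\ell-\#\T_0)/C_2\rfloor$. Since $C_2$ is an integer, we have $C_2(N+1)\ge\#\T_\ell-\#\T_0+1$.
\end{proof}

\appendix
\section{Perturbed contractions}\label{app}

The following argument is standard in the analysis of adaptive methods, cf.~\cite{CFPP,Fei}.

\begin{lemma}[Decay in the mean]\label{lem_seq}
Let $z$ and $z_j$ be as in~\eqref{qo}, and let $q\in(0,1)$. Suppose that the numbers $x_j\ge0$ satisfy
\[
x_{j+1}\le q\,x_j+C\|z_{j+1}-z_j\|_V,\qquad\|z-z_j\|_V\le Cx_j\qquad\forall j\ge0,
\]
with $C\ls1$. Then
\[
\frac1N\sum_{j=i+1}^{i+N}x_j^2\ls(1-q)^{-2}N^{-\nu}x_i^2\qquad\forall i\ge0,\ N\ge1.
\]
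\end{lemma}

\begin{proof}
For $j>i$, iterating the recursion gives
\[
x_j\le q^{j-i}x_i+C\sum_{l=i}^{j-1}q^{j-1-l}\|z_{l+1}-z_l\|_V.
\]
Young's inequality for convolutions and~\eqref{qo} then yield
\[
\sum_{j=i+1}^{i+N}x_j^2\ls(1-q)^{-2}\Big(x_i^2+\sum_{l=i}^{i+N-1}\|z_{l+1}-z_l\|_V^2\Big)\ls(1-q)^{-2}N^{1-\nu}x_i^2.\qedhere
\]
\end{proof}

\end{document}
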